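# The standard conjectures for hyper-Kähler varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Grothendieck's standard conjectures for every projective hyper-Kähler manifold with $b_2\ge5$, with no assumption on its deformation type. We also prove that every rational Hodge isometry between the second cohomology groups of two deformation equivalent such manifolds is algebraic. Both results come from hyperholomorphic Fourier–Mukai kernels, which we construct from a pair of Lagrangian fibrations without any description of their singular fibres.

## 1. Introduction

A *hyper-Kähler manifold* is a simply connected compact Kähler manifold whose holomorphic 2-forms are spanned by a symplectic form $\sigma$. We write $2n$ for its dimension and $q$ for its Beauville–Bogomolov form. Cycles have rational coefficients.

The Lefschetz standard conjecture for a smooth projective variety says that the inverses of the hard Lefschetz isomorphisms are induced by algebraic cycles. Over $\mathbb C$ it implies the other standard conjectures, and it is stable under products [Kl].

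Floccari, Fu and Zhang [FFZ] ask how the motive of an arbitrary hyper-Kähler variety is controlled by its degree-two part. They name the standard conjectures as the first obstacle to treating this question with algebraic cycles, and they pass to André motives. The best previous results on this obstacle are the following.

* The standard conjectures hold for $K3^{[n]}$ type, by Charles–Markman [CM].
* They hold for OG10 type, by Hartlieb–Shah [HS], after special cases in [FFZ] and [ACLS].
* They hold for generalized Kummer type, by Foster [Fo] and Donovan–Wang–Zhang [DWZ]; see [WW, Proposition 4.3] and also [FF].
* For arbitrary deformation type, Voisin [Vo] treated degree two for varieties with a Lagrangian fibration. Ancona–Cavicchi–Laterveer–Saccà [ACLS] treated all degrees for Lagrangian fibrations satisfying additional hypotheses.

Rational Hodge isometries are algebraic for K3 surfaces, by Buskin [Bu] and Huybrechts [H3], and for $K3^{[n]}$ type, by Markman [Ma]. For arbitrary deformation type the Mumford–Tate conjecture is now known [IZ], but it produces no algebraic cycles.

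**Theorem A.** *Every projective hyper-Kähler manifold with $b_2\ge5$ satisfies the Lefschetz standard conjecture. Hence, on any product of such manifolds, the Künneth projectors are algebraic and homological equivalence equals numerical equivalence.*

**Theorem B.** *Let $Y,Z$ be deformation equivalent projective hyper-Kähler manifolds with $b_2\ge5$. Every Hodge isometry $H^2(Y,\mathbb Q)\to H^2(Z,\mathbb Q)$ is induced by an algebraic cycle. If such an isometry exists, the homological motives of $Y$ and $Z$ are isomorphic.*

These theorems cover the remaining known type, OG6, and every deformation type with $b_2\geq 5$ yet to be discovered. Their only unpublished input is the hyper-Kähler SYZ theorem [EM, OA]. It is used once, to find in each deformation class a manifold to which the next theorem applies. We do not treat $b_2=3$, and we do not prove the conjecture of [FFZ] that the defect group is trivial. For $b_2=4$ see Remark 6.4.

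For $x\in H^2(X)$ define $x^*\in H^{4n-2}(X)$ by $\int x^*y=q(x,y)$. The *mixed part* of a class $c\in H^4(X_1\times X_2)$ is the bilinear form
$$\mu_c(x,y)=\int c\cdot(x^*\boxtimes y^*).$$
It records the $H^2\otimes H^2$ component of $c$. For a sheaf $E$ of rank $r>0$ put $\kappa(E)=\operatorname{ch}(E)e^{-c_1(E)/r}$, and let $\kappa_2(E)$ be its component in $H^4$. Let $\rho_v$ denote the reflection in a non-isotropic vector $v$.

**Theorem C.** *Let $X$ be a projective hyper-Kähler manifold of Picard number two with two different Lagrangian fibrations $\pi_i:X\to B_i$. Let $h_i$ be the pullback of a very ample class on $B_i$. Let $v\in \mathrm{NS}(X)_{\mathbb Q}$ be non-isotropic and put $\psi=-\operatorname{sign}(q(v))\,\rho_v$. There is a vector bundle $E$ on $X\times X$ such that:*

1. *$E$ is the kernel of an autoequivalence of $D^b(X)$;*
2. *the mixed part of $\kappa_2(E)$ is a nonzero multiple of $q(\rho_vx,y)$;*
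3. *for $\omega=h_1+\varepsilon h_2$ with $\varepsilon>0$ small, $\mathbb P(E)$ has a unitary connection that is hyperholomorphic for the product metric with Kähler classes $\omega,\psi\omega$ and symplectic forms $\sigma,\psi\sigma$.*

**Method.** We convolve relative Fourier–Mukai kernels for the two fibrations. This idea is due to Kapustka–Kapustka [KK] and was developed in [HS]. The passage from such a bundle to algebraic cycles follows Markman [Ma]. The construction in [HS] starts from Cohen–Macaulay Poincaré sheaves, which were available only for special fibrations with integral fibres, such as those of Arinkin [Ar].

We reverse the order of the argument. First we construct the relative kernels only over the complement of a codimension-two subset of the base (§3). This is enough to compute the mixed part of $\kappa_2$ of their convolution (§§4–5). A new criterion shows that the mixed part alone forces hyperholomorphy (§2). Hyperholomorphy then forces the kernels to be Cohen–Macaulay everywhere and to define equivalences (§5).

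## 2. Hyperholomorphic connections on a product

A Kähler class determines a hyper-Kähler metric, with complex structures $I,J,K$ and Kähler forms $\omega_I,\omega_J,\omega_K$. Here $I$ is the given complex structure, $\sigma=\omega_J+i\omega_K$ after scaling, and $q(\omega_I)=q(\omega_J)$.

Following Verbitsky [V1], a connection is *hyperholomorphic* if its curvature has type $(1,1)$ for both $I$ and $J$. The curvature is then primitive of type $(1,1)$ for every complex structure in the twistor family. We will use Bochner's principle: on a compact Kähler manifold, holomorphic sections of a unitary bundle with primitive $(1,1)$ curvature are parallel.

Let $X_1,X_2$ be hyper-Kähler manifolds of dimension $2n$ with such metrics, and give $X_1\times X_2$ the product structure.

**Proposition 2.1.** *Let $S\subset X_1\times X_2$ be a closed analytic subset of codimension at least three. Let $P$ be a $PU(r)$-bundle on its complement, with a connection whose curvature $F$ is square integrable, primitive and of type $(1,1)$. Let $c\in H^4(X_1\times X_2,\mathbb R)$ restrict to $[\operatorname{tr}F\wedge F]$. Assume:*

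*(a) $\mu_c(\omega_I^1,\omega_I^2)=\mu_c(\omega_J^1,\omega_J^2)$;*

*(b) for a dense set of $x\in X_1$, the bundle $\operatorname{ad}P$ has no nonzero parallel section on $(\{x\}\times X_2)\setminus S$, and likewise with the factors exchanged.*

*Then the connection is hyperholomorphic.*

*Proof.* The form $\operatorname{tr}F\wedge F$ is integrable. Its boundary is a flat current of dimension $8n-5$ supported on $S$, which has real dimension at most $8n-6$. The boundary therefore vanishes [Fe, 4.1.20]. Restriction to the complement of $S$ is injective on $H^4$, so this closed current represents $c$.

Decompose a real 2-form as $f=f_1+f_2+f_{12}$ according to the two factors. For $L\in\{I,J\}$, expansion in unitary bases gives
$$\langle f\wedge f,\ \omega^1_L\wedge\omega^2_L\rangle=2(\Lambda_Lf_1)(\Lambda_Lf_2)-\langle f_{12},Lf_{12}\rangle, \tag{2.1}$$
where $(Lf)(u,w)=f(Lu,Lw)$. Suppose $f$ is primitive of type $(1,1)$ for $I$. Then $\Lambda_If_1=-\Lambda_If_2$, $\Lambda_Jf_i=0$ and $If_{12}=f_{12}$. So the value of (2.1) for $J$ minus its value for $I$ is
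$$2(\Lambda_If_1)^2+\tfrac12|f_{12}-Jf_{12}|^2 .$$

Apply this to the components of $F$ in an orthonormal basis of $\mathfrak{su}(r)$, and integrate. By the Fujiki relation, $x^{2n-1}$ is a fixed multiple of $q(x)^{n-1}x^*$. Hence (a) says that the integral is zero. Thus $F_{12}$ has type $(1,1)$ for $J$.

Now take $u\in T_J^{0,1}X_1$ and $w,w'\in T_J^{0,1}X_2$ in the Bianchi identity
$$(\nabla_uF)(w,w')+(\nabla_wF)(w',u)+(\nabla_{w'}F)(u,w)=0 .$$
The last two terms vanish, because $F_{12}$ has type $(1,1)$ for $J$. So $\nabla_uF_2^{0,2}=0$, where types refer to $J$. The parallel operator $I$ fixes $F_2$ and exchanges the $J$-types $(0,2)$ and $(2,0)$. Hence $\nabla_uF_2^{2,0}=0$ as well.

The form $F_2^{2,0}+F_2^{0,2}$ is real, so it is parallel in all directions tangent to $X_1$. Evaluated on two tangent vectors at $z\in X_2$, it gives a parallel section of $\operatorname{ad}P$ on $(X_1\times\{z\})\setminus S$. By (b) and continuity it vanishes. The same argument applies to $F_1$. ∎

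**Lemma 2.2.** *Let $E,E'$ be nonzero reflexive sheaves on a germ of a complex manifold. If $\mathcal End\,E$ is free, then $E$ is free. If $(E\otimes E')^{\vee\vee}$ is free, then $E$ and $E'$ are free.*

*Proof.* Suppose $\mathcal A=\mathcal End\,E$ is free. The map $\mathcal A\otimes\mathcal A^{op}\to\mathcal End\,\mathcal A$ is an isomorphism in codimension one, hence an isomorphism. So $\mathcal A$ is an Azumaya algebra, and on a germ it is a matrix algebra. Then $E$ is a sum of reflexive sheaves of rank one, and these are free.

For the second statement, the endomorphism sheaf of $(E\otimes E')^{\vee\vee}$ is $(\mathcal End\,E\otimes\mathcal End\,E')^{\vee\vee}$. It is free, and the trace splits off $\mathcal End\,E$ and $\mathcal End\,E'$ as direct summands. ∎

We use two theorems of Bando and Siu [BS, Theorems 2 and 3].

* A slope-stable reflexive sheaf on a compact Kähler manifold has a Hermite–Einstein metric with square integrable curvature on its locally free locus.
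* Suppose a Hermite–Einstein bundle is defined outside a closed set of locally finite Hausdorff measure in real codimension four, and has square integrable curvature. Then it extends as a reflexive sheaf, and the metric extends smoothly wherever this extension is locally free.

**Corollary 2.3.** *Let $E$ be a slope-stable reflexive sheaf on $X_1\times X_2$, with non-locally-free locus $S$. Assume that $\kappa_2(E)$ satisfies (a). Assume that, off $S$, the general slices of $E$ in both directions have only scalar holomorphic endomorphisms. Then $\mathbb P(E)$ has a hyperholomorphic connection off $S$, and $S$ is analytic for $J$.*

*Proof.* Since $\operatorname{codim}S\ge3$, Proposition 2.1 applies to the Bando–Siu connection. So $\mathcal End\,E$ is a $J$-holomorphic Hermite–Einstein bundle off $S$. Let $S_J\subset S$ be the non-locally-free locus of its reflexive extension for $J$. This set is $J$-analytic.

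The connection extends smoothly over $S\setminus S_J$, and its curvature has type $(1,1)$ for $I$ by continuity. So the reflexive sheaf $\mathcal End\,E$ is locally free there. Lemma 2.2 gives $S=S_J$. ∎

**Lemma 2.4.** *Let $X$ be hyper-Kähler. A closed $J$-analytic subset of $X$ that contains an $I$-holomorphic Lagrangian subvariety $C$ is all of $X$.*

*Proof.* At a smooth point of $C$ we have $\omega_J|_C=0$, so $TX=TC\oplus J\,TC$. Thus $C$ is maximally totally real for $J$, and a $J$-holomorphic germ vanishing on $C$ is zero. ∎

## 3. Relative kernels in codimension one

In §§3–5, $X$ is as in Theorem C. The bases $B_i$ are normal projective varieties of dimension $n$; we do not need them to be smooth. By Matsushita [Mt], every component of every fibre is Lagrangian, and the smooth fibres are abelian varieties. Being equidimensional over a normal base, $\pi_i$ is universally open, so $X\times_{B_i}X$ is irreducible. The class $h_1+h_2$ is ample, so $X\to B_1\times B_2$ is finite.

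Let $\pi:X\to B$ be one of the fibrations, $h$ its class, and $\eta$ the class of the other. We use the same letters for the line bundles. Then $\eta$ is relatively ample and $h^{n+1}=\eta^{n+1}=0$.

A *general curve* $\ell\subset B$ is an intersection of $n-1$ general hyperplane sections. Its preimage $X_\ell$ is smooth of dimension $n+1$, with canonical bundle $h^{\otimes(n-1)}$.

### The kernel on smooth fibres

Let $B^\circ\subset B_{\rm reg}$ be the locus over which $\pi$ is smooth, and $X^\circ$ its preimage. Then $X^\circ$ is a torsor under an abelian scheme $\mathcal J$, with polarization $\varphi_\eta:\mathcal J\to\mathcal J^\vee$.

Let $N\neq0$ be an even integer, of either sign, such that $N/2$ kills $\ker\varphi_\eta$. Put $\lambda=\frac{|N|}2\varphi_\eta^{-1}:\mathcal J^\vee\to\mathcal J$. Let $\Theta$ be the pullback of the Poincaré bundle by $(\mathrm{id},\lambda)$. It is symmetric and relatively ample, with $\varphi_\Theta=|N|\varphi_\eta^{-1}$. Let $V$ be the Fourier transform of $\Theta$ if $N<0$, and the dual of that transform if $N>0$.

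By Mukai [Mu], $V$ is a vector bundle with the following properties on each fibre $A$ of $\mathcal J$.

* **(V1)** $\operatorname{ch}V=|N|^n\chi(\eta|_A)^{-1}e^{\eta/N}$. So its Hilbert polynomial is $p(m)=\operatorname{sign}(N)^n(Nm+1)^n$.
* **(V2)** $t_{Na}^*V\cong V\otimes\varphi_\eta(a)$ for $a\in A$, and $[-1]^*V\cong V$.
* **(V3)** $V$ is simple, and $\varphi_\Theta^*V$ is a sum of copies of a line bundle. Hence $V$ is slope-stable, and $\mathcal End\,V$ is a sum of torsion line bundles, exactly one of which is trivial.
* **(V4)** Convolution with $V$ is an equivalence, both on $A$ and relatively over $B^\circ$. In particular, distinct translates of $V$ have no Ext groups between them.

Let $\mathcal K^\circ$ be the pullback of $V$ by the difference map $X^\circ\times_{B^\circ}X^\circ\to\mathcal J$, $(x,y)\mapsto y-x$. Let $V_x$ be its slice at $x$.

Let $\mathcal M\to B$ be Simpson's projective moduli space of $\eta$-semistable sheaves on the fibres, with Hilbert polynomial $p$. A subsheaf with Hilbert polynomial $cp$ has $c\in\mathbb Z$, because $p(0)=\pm1$. So all these sheaves are stable, and $\mathcal M$ carries a universal sheaf [HL, §§4.3, 4.6].

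### A dimension estimate

Let $a$ be a holomorphic function on a small Stein open set $D\subset B$. The Hamiltonian vector field $v_a$ of $\pi^*a$ preserves the fibres, and all such fields commute. Let $t_a$ be its time-one flow, which is a translation on each smooth fibre. Put
$$L_a=t_a^*\eta\otimes\eta^{-1},\qquad \theta(a)=[\iota_{v_a}\omega_0]\in H^1(X_D,\mathcal O),$$
where $\omega_0$ is a Kähler form in the class $h+\eta$. Up to a universal nonzero constant, $\theta(a)$ is the derivative of $L_{sa}$ at $s=0$.

The next lemma is a version of Arinkin's support estimate [Ar]. We use it in two situations:

* $Z=B$ and $G=X$, with $u:G\to X$ the identity;
* $Z$ is a general curve and $u:G\to X_Z$ is a birational morphism of projective varieties.

In both, the fibres of $G\to Z$ have dimension $n$.

**Lemma 3.1.** *Let $\mathcal P$ be a coherent sheaf on $G\times_ZX_Z$, flat over $G$. Let $b\in Z\cap D$, and let $W\subset\mathcal O(D)$ be a finite-dimensional space such that $v_a$ has no zero on $X_b$ for $0\ne a\in W$. Assume that the flows $t_a$, $a\in W$, lift to $G_D$. Assume also that*
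$$(1\times t_{Na})^*\mathcal P\cong\mathcal P\otimes(L'_a\boxtimes L_a) \tag{3.1}$$
*for a holomorphic family of line bundles $L_a'$ on $G_D$ that agrees with $u^*L_a^{-1}$ on general fibres. Then, for each $y\in G_b$, the set*
$$\Gamma_y=\{y'\in G_b:\operatorname{Ext}^*_{X_Z}(\mathcal P_y,\mathcal P_{y'})\ne0\}$$
*has dimension at most $n-\dim W$.*

*Proof.* Let $C$ be a smooth connected projective variety with a map to $\Gamma_y$. We first show that $\theta(a)$ pulls back to zero on $C$.

The complexes $R\operatorname{Hom}(\mathcal P_y,\mathcal P_{y'})$ form a perfect complex $Q$ on $C$ with full support. By (3.1), $Q\cong Q\otimes L'_a|_C$. Taking the determinant of a cohomology sheaf of positive rank shows that $L'_a|_C$ is torsion for every $a$. So this family of line bundles is constant.

Let $G'\to G$ be a resolution, equal to the identity if $G=X$. The sheaf $R^1\pi_*\mathcal O_{G'}$ is torsion free, by Kollár's theorem on higher direct images of canonical sheaves [K1]. For $G'=X$ this applies directly, and over a curve one combines it with relative duality. So the derivatives of $L'_a$ and $u^*L_a^{-1}$, which agree on general fibres, agree on $G'_D$. Replace $C$ by a smooth projective variety that dominates it and lifts to $G'$. Pullback on $H^1(\mathcal O)$ is injective, so the claim follows.

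Let $\tilde G$ be an equivariant resolution of a component of $(G_b)_{\rm red}$ [K2, 3.9.1]. On $\tilde G$ write
$$\iota_{v_a}u^*\omega_0=\overline{\alpha_a}+\bar\partial\phi_a,$$
with $\alpha_a$ a holomorphic 1-form and $\phi_a$ a smooth function. The function $\alpha_a(v_a)$ is constant.

Suppose this constant is zero for some $a\neq0$. Then $\bar v_a(\phi_a)=u^*\omega_0(v_a,\bar v_a)$ has constant argument and is bounded away from zero. Pull back along an orbit $\mathbb C\to\tilde G$ and apply Stokes' formula on a disc of radius $R$. The interior integral grows like $R^2$ and the boundary integral is $O(R)$, a contradiction.

So the $\alpha_a$ form a space of pointwise independent 1-forms, of dimension $\dim W$. By the first part they vanish on every subvariety of $\tilde G$ mapping to $\Gamma_y$. Such a subvariety has codimension at least $\dim W$. ∎

### Extension over codimension one

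We use the criterion of Bridgeland–Maciocia [BM, Theorem 6.1] in the following form.

> Let $Z$ be smooth projective and $M$ integral projective, both of dimension $e$. Let $\mathcal P$ be a flat family of simple sheaves on $Z$ parametrized by $M$, with injective Kodaira–Spencer maps. Assume $\mathcal P_y\otimes\omega_Z\cong\mathcal P_y$, and $\operatorname{Hom}(\mathcal P_y,\mathcal P_{y'})=0$ for $y\ne y'$. If the locus in $M\times M$ where $\operatorname{Ext}^*(\mathcal P_y,\mathcal P_{y'})\ne0$ has dimension at most $e+1$, then $M$ is smooth and $\mathcal P$ defines an equivalence $\Phi:D^b(M)\to D^b(Z)$.

It is stated there for complete families, so we recall why injectivity suffices. Off the diagonal only $\operatorname{Ext}^1,\dots,\operatorname{Ext}^{e-1}$ occur. By the intersection theorem [BKR, Corollary 5.2], a component of the locus other than the diagonal would have dimension at least $e+2$, so there is none. Let $\Phi^L$ be the left adjoint. Then $\Phi^L\Phi(\mathcal O_y)$ is supported at $y$ and has homological dimension at most $e$. Its $H^0$ is $\mathcal O_y$, by simplicity and injectivity of the Kodaira–Spencer map. So $M$ is smooth [BKR, Corollary 5.3], and the criterion of Bondal–Orlov and Bridgeland [Br] applies.

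**Proposition 3.2.** *There is an open set $B^\circ\subset U\subset B_{\rm reg}$, with complement of codimension at least two in $B$, over which $\mathcal K^\circ$ extends to a Cohen–Macaulay sheaf $\mathcal K_U$ on $X_U\times_UX_U$. Over the first factor it is a flat family of sheaves in $\mathcal M$. For a general curve $\ell$, its restriction defines an autoequivalence of $D^b(X_\ell)$.*

*Proof.* The morphism $X^\circ\to\mathcal M$, $x\mapsto V_x$, is injective. Let $M$ be the closure of its image and $G\subset X\times_BM$ the closure of its graph. Let $\mathcal P$ be the universal sheaf. For general $\ell$, both $M_\ell$ and $G_\ell$ are integral by Bertini's theorem.

Fix $b\in\ell$ and let $W$ be spanned by $n-1$ local equations of $\ell$. Since $\pi$ is transverse to $\ell$, the fields $v_a$ with $a\neq0$ have no zero on $X_b$. They act on $\mathcal M$, compatibly with $x\mapsto V_x$, so they lift to $G_\ell$.

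The sheaves $(1\times t_{Na})^*\mathcal P$ and $\mathcal P\otimes L_a$ are families of stable sheaves with Hilbert polynomial $p$, parametrized by $W\times G_{\ell\cap D}$. By (V2) they are isomorphic at general points. By semicontinuity and stability they differ by a line bundle from the parameter space. This gives (3.1), and (V2) identifies $L'_a$ with $L_a^{-1}$ on smooth fibres.

Lemma 3.1 now gives $\dim\Gamma_y\le1$. Over $B^\circ$ the Ext locus is the diagonal, by (V4). So the Ext locus in $M_\ell\times M_\ell$ has dimension at most $n+1$. The Kodaira–Spencer maps are injective, since a deformation of a sheaf determines the deformation of the point of $\ell$ over which it lies. The criterion shows that $M_\ell$ is smooth and that $D^b(M_\ell)\simeq D^b(X_\ell)$.

The equivalence commutes with Serre functors and with tensoring by $h$. So the canonical bundle of $M_\ell$ is also $h^{\otimes(n-1)}$. Thus $X_\ell$ and $M_\ell$ are birational minimal models over $\ell$, hence isomorphic in codimension one.

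The strict transform on $X$ of an ample class on $M$ has the form $c\eta+c'h$, because $X$ has Picard number two. Restriction to a general fibre shows $c>0$, so this class is relatively ample. Hence $X_\ell\dashrightarrow M_\ell$ is an isomorphism. By Zariski's main theorem, $G\to X$ is an isomorphism near $X_\ell$. So $X\dashrightarrow M$ is a morphism over an open set $U$ containing a general curve. Pull back $\mathcal P$, and twist by a line bundle on the first factor so that the result extends $\mathcal K^\circ$.

For $y\in M_\ell$ the sheaf $\mathcal P_y$ is pure of dimension $n$, so its non-Cohen–Macaulay locus has dimension at most $n-2$. By (3.1) this locus is invariant under $W$, whose orbits have dimension $n-1$. It is therefore empty. After removing from $U$ a closed set that misses $\ell$, the sheaf $\mathcal K_U$ is Cohen–Macaulay. ∎

Let $\mathcal K$ be the direct image of $\mathcal K_U$ on $X\times_BX$. It is coherent, because the complement has codimension at least two. We call $\mathcal K$ and its transpose the *admissible kernels* for $(\pi,N)$.

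Both admissible kernels are given by $V$ on smooth fibres and define equivalences over general curves. Wherever they are Cohen–Macaulay they are flat over both factors, since $X$ is smooth and the projections are equidimensional.

## 4. The action on cohomology

In §§4–5 we rescale $q$ so that $q(h,\eta)=1$. Put $\delta=\int h^n\eta^n/n!$. Let $T=\mathrm{NS}(X)^\perp\subset H^2(X,\mathbb Q)$; it is an irreducible Hodge structure with $T^{2,0}=\mathbb C\sigma$. Write $\alpha\equiv\beta$ if $(\alpha-\beta)h^{n-1}\eta^{n-1}=0$.

Fix an admissible kernel, viewed as a sheaf on $X\times X$. Let $\Psi$ be the action of its Mukai vector on $H^*(X,\mathbb Q)$, multiplied by $\operatorname{sign}(N)^n$. It commutes with multiplication by $h$.

**Proposition 4.1.** *There is $\nu\in\mathbb Q$ such that, for all $\xi\in T$,*
$$\Psi\Big(\frac{\eta^n}{n!}\Big)\equiv N^ne^{\eta/N+\nu h},\qquad
\Psi\Big(\frac{h\eta^{n-1}}{(n-1)!}\Big)\equiv N^{n-1}h\Big(n+\frac{(n-1)\eta}N\Big),\qquad
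\Psi\Big(\frac{\xi\eta^{n-1}}{(n-1)!}\Big)\equiv N^{n-1}\xi .$$

*Proof.* **Step 1: smooth fibres.** On a smooth fibre $A$, the map $\Psi$ is the Pontryagin product with $N^n\chi(\eta|_A)^{-1}e^{\eta/N}$. Put $w=Nm+1$. A computation in a symplectic basis gives, for $\zeta\in H^1(A)$,
$$\Psi(e^{m\eta})=w^ne^{m\eta/w},\qquad \Psi\Big(\frac{\zeta\eta^{n-1}}{(n-1)!}\Big)=N^{n-1}\zeta e^{\eta/N}. \tag{4.1}$$
The second formula of the proposition involves only restriction to $A$. It follows by taking the coefficient of $m^{n-1}$ in (4.1).

**Step 2: transcendental classes.** The degree-zero part of $\Psi(\xi\eta^{n-1})$ vanishes, and so does the integral of its degree-four part against $h^{n-1}\eta^{n-1}$. Indeed, both are morphisms of Hodge structures from $T$ to a Tate structure.

Let $e(\xi)$ be the degree-two part of $\Psi(\xi\eta^{n-1}/(n-1)!)-N^{n-1}\xi$. Choose a nonempty affine open set $\ell^\circ\subset\ell\cap B^\circ$ in a general curve. The kernel of $H^k(X_{\ell^\circ})\to H^k(A)$ is $H^1(\ell^\circ,R^{k-1}\pi_*\mathbb Q)$. On these kernels $\eta$ and $\Psi$ act through their actions on the local systems.

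Since $\sigma|_A=0$, we have $\xi|_A=0$. So (4.1) shows that $e(\xi)$ vanishes on $X_{\ell^\circ}$. On the other hand $\sigma|_{X_\ell}$ is a nonzero holomorphic form, so its class is nonzero on $X_{\ell^\circ}$. Thus the morphism of Hodge structures $e:T\to H^2(X)$ kills $\sigma$, and $e=0$.

**Step 3: a vanishing statement.** Let $\Psi'$ be the map attached to the transposed kernel, so that $\int\Psi(\alpha)\beta=\int\alpha\Psi'(\beta)$ for even classes. Write $\sqrt{\operatorname{td}X}=1+k$. By (4.1), and since $\mathrm{NS}(X)_{\mathbb Q}=\langle h,\eta\rangle$, we can write
$$u_m:=\Psi'\big(e^{m\eta}(1+k)\big)=w^ne^{m\eta/w+\nu_mh}(1+k_m),\qquad k_m\in H^{\ge4}(X).$$
Here $\nu_m$ and $k_m$ are rational functions of $m$.

For $m\gg0$, the transposed equivalence of $D^b(X_\ell)$ sends $\eta^{\otimes m}$ to a vector bundle $\mathcal V_m$. On $X_\ell$ we have $1+k_m=(1+k)\kappa(\mathcal V_m)/\operatorname{rk}\mathcal V_m$. We claim:

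$(*)$ *The restrictions of $h$, $k$ and all $k_m$ with $m\gg0$ lie in a graded subalgebra of $H^*(X_\ell,\mathbb C)$ that vanishes in degrees above four.*

This is an instance of Bott's vanishing argument [Bo]. The Hamiltonian fields of the local equations of $\ell$ span an integrable subbundle $\mathcal F\cong(h^{-1})^{\oplus(n-1)}$ of $T_{X_\ell}$. It is tangent to the fibres, and the quotient $\mathcal N=T_{X_\ell}/\mathcal F$ has rank two. The images of $H^j(\Lambda^j\mathcal N^\vee)\to H^j(\Omega^j_{X_\ell})$ form a subalgebra that vanishes for $j\ge3$.

This subalgebra contains the Chern character of any bundle with a holomorphic partial connection along $\mathcal F$, because the Atiyah class of such a bundle lifts to $\mathcal N^\vee$. This applies to $h$, and to $\mathcal N$ with its Bott connection. The bundle $T_X|_{X_\ell}$ is filtered with quotients $\mathcal F$, $\mathcal N$ and $h^{\oplus(n-1)}$, so the subalgebra contains $k$.

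The equivalence commutes with tensoring by $h$, so
$$H^1(X_\ell,\mathcal End\,\mathcal V_m\otimes h)\cong H^1(X_\ell,h).$$
Hence $H^1(\mathcal End_0\mathcal V_m\otimes\mathcal F^\vee)=0$, where $\mathcal End_0$ is the trace-free part. So the trace-free Atiyah class of $\mathcal V_m$ lifts to $\mathcal N^\vee$, and the subalgebra contains $\kappa(\mathcal V_m)$. This proves $(*)$.

**Step 4: the Euler form.** The equivalence preserves $\chi(X_\ell;\eta^{\otimes m},\eta^{\otimes m'}\otimes h^{\otimes j})$. The Chern character of $\mathcal O_{X_\ell}$ on $X$ is $h^{n-1}e^{-(n-1)h/2}$. Riemann–Roch gives a polynomial identity in $j$, and at $j=(n-1)/2$ it reads
$$\int u_m^\vee u_{m'}h^{n-1}=\int e^{(m'-m)\eta}(1+k)^2h^{n-1}. \tag{4.2}$$
Here $\vee$ acts by $(-1)^i$ on $H^{2i}$.

Put
$$s(\gamma)=\frac1{(n-1)!\,\delta}\int\gamma\,h^{n-1}\eta^{n-1},\qquad s=s(k),\qquad s_m=s(k_m),\qquad w'=Nm'+1 .$$
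Note that $m'/w'-m/w=(m'-m)/ww'$. Expand (4.2) using $(*)$ and $\eta^{n+1}=0$, and divide by $\delta(m'-m)^{n-1}$. We obtain
$$(m'-m)(\nu_{m'}-\nu_m)+ww'(s_m+s_{m'})=2s .$$
This is an identity of rational functions. Setting $m'=m$ gives $s_m=s/w^2$. Substituting back gives $\nu_{m'}-\nu_m=sN(1/w'-1/w)$. So $\nu_m=\nu+sN/w$ for a constant $\nu$.

Finally let $\gamma=\Psi(\eta^n/n!)$, with components $\gamma_i\in H^{2i}$. By (4.1), $\gamma_0=N^n$ and $\gamma_1=N^n(\eta/N+\nu'h)$ for some $\nu'$. By adjunction,
$$\int\gamma\,e^{m\eta}(1+k)h^{n-1}=\int\frac{\eta^n}{n!}u_mh^{n-1}=\delta\,(\nu w^n+sNw^{n-1}).$$
The coefficient of $m^n$ gives $\nu'=\nu$. The coefficient of $m^{n-1}$ gives
$$s(\gamma_2)+N^ns=n\nu N^{n-1}+N^ns.$$
Thus $s(\gamma_2)=n\nu N^{n-1}=s(N^ne^{\eta/N+\nu h})$, which proves the first formula. ∎

## 5. Proof of Theorem C

Rescale $v$ so that $v=N_1h_1+N_2h_2$, where the nonzero integer $N_i$ is divisible enough for §3 to apply to $\pi_i$. Let $\mathcal K_i$ be any admissible kernel for $(\pi_i,N_i)$, with open set $U_i\subset B_i$. Put
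$$\mathcal Y=\{(x,y,z)\in X^3:\pi_1x=\pi_1y,\ \pi_2z=\pi_2y\}.$$
The projection $f:\mathcal Y\to X\times X$, $(x,y,z)\mapsto(x,z)$, is finite.

Over $U_1\times U_2$ the sheaf $\mathcal K_1(x,y)\otimes\mathcal K_2(z,y)$ is flat over the middle factor with Cohen–Macaulay fibres. So it is Cohen–Macaulay of dimension $4n$. Let $\mathcal G$ be its direct image on $\mathcal Y$, and put
$$E=f_*\mathcal G .$$
This sheaf is reflexive, and locally free over $U_1\times U_2$. Let $r$ be its rank and $S$ its non-locally-free locus.

**Lemma 5.1.** *The mixed part of $\kappa_2(E)/r$ is $\ \mu(x,y)=q(\rho_vx,y)/(nN_1N_2)$.*

*Proof.* Over $U_1\times U_2$, the sheaf $E$ agrees with the derived convolution of the two kernels. The codimension-two components of the complement have the form $Z\times X$ or $X\times Z$, and their classes have no mixed part. So we may compute with the convolution. Its Mukai vector pairs with $\alpha\boxtimes\beta$ to give $\pm\int\Psi_1(\alpha)\Psi_2(\beta)$. We may also replace $\Psi_i$ by $e^{-\nu_ih_i}\Psi_i$, since this does not change $\kappa$.

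Put $\langle\gamma\rangle=\int\gamma\,h_1^{n-1}h_2^{n-1}/(n!\,\delta)$. For $\xi,\xi'\in T$ the Fujiki relation gives
$$\langle h_1h_2\rangle=1,\qquad\langle h_i^2\rangle=\langle h_i\xi\rangle=0,\qquad\langle\xi\xi'\rangle=q(\xi,\xi')/n .$$
In the notation of §4 it follows that
$$\mathrm{pt}=\frac{h^n\eta^n}{n!\,\delta},\qquad\eta^*=\frac{h^{n-1}\eta^n}{n!\,\delta},\qquad h^*=\frac{h^n\eta^{n-1}}{n!\,\delta},\qquad\xi^*=\frac{h^{n-1}\xi\eta^{n-1}}{(n-1)!\,\delta}.$$
For these classes $\alpha$, Proposition 4.1 gives $e^{-\nu h}\Psi(\alpha)=(N^n/\delta)\,h^{n-1}a(\alpha)$, where
$$a(\mathrm{pt})\equiv h+\frac{h\eta}N,\qquad a(\eta^*)\equiv1+\frac\eta N,\qquad a(h^*)\equiv\frac hN+\Big(1-\frac1n\Big)\frac{h\eta}{N^2},\qquad a(\xi^*)\equiv\frac\xi N .$$

Let $a_1,a_2$ be these maps for $(h,\eta,N)=(h_1,h_2,N_1)$ and $(h_2,h_1,N_2)$. Since $\langle a_1(\mathrm{pt})a_2(\mathrm{pt})\rangle=1$, we have
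$$\mu(x,y)=\langle a_1(x^*)a_2(y^*)\rangle-\langle a_1(x^*)a_2(\mathrm{pt})\rangle\,\langle a_1(\mathrm{pt})a_2(y^*)\rangle .$$
Substitution gives
$$\mu(h_i,h_i)=-\frac1{nN_i^2},\qquad\mu(h_1,h_2)=\mu(h_2,h_1)=0,\qquad\mu(\xi,\xi')=\frac{q(\xi,\xi')}{nN_1N_2},$$
and $\mu(h_i,\xi)=\mu(\xi,h_i)=0$. This is the stated form, because $\rho_vh_1=-(N_2/N_1)h_2$, $\rho_vh_2=-(N_1/N_2)h_1$, and $\rho_v$ fixes $T$. ∎

With $c=|N_2/N_1|$ we have $\psi h_1=ch_2$ and $\psi h_2=c^{-1}h_1$. So $\psi\omega$ is Kähler for $\omega=h_1+\varepsilon h_2$.

**Lemma 5.2.** *For small $\varepsilon>0$, the sheaf $E$ is slope-stable for the pair of classes $(\omega,\psi\omega)$. Off $S$, its general slices in both directions have only scalar endomorphisms.*

*Proof.* The Kähler class on $X\times X$ is $\alpha+\varepsilon\beta$, where $\alpha=h_1\boxtimes1+1\boxtimes ch_2$ and $\beta=h_2\boxtimes1+1\boxtimes c^{-1}h_1$. Its $(4n-1)$-st power is a positive multiple of
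$$\alpha^{2n}\beta^{2n-1}+\varepsilon\,\alpha^{2n-1}\beta^{2n}.$$

The first term computes slopes on the geometric generic fibre $A_1\times A_2$ of $\pi_1\times\pi_2$. There $E$ is the direct sum of the bundles $\mathcal K_1(\cdot,y)\boxtimes\mathcal K_2(\cdot,y)$ for $y\in A_1\cap A_2$. By (V3) and (V4) these are stable, of equal slope, and pairwise non-isomorphic. The Galois group permutes them transitively, since $X$ is irreducible. So every subsheaf of $E$ of rank strictly between $0$ and $r$ has smaller slope for the first term. By integrality the gap is bounded below by a positive constant.

Slopes of subsheaves of $E$ for the second term are bounded above, since that term is a product of nef classes. Stability for small $\varepsilon$ follows.

Now let $x$ be general, in the fibre $A_1$ of $\pi_1$, and let $\ell\subset B_2$ be a general curve. Then $C=A_1\cap\pi_2^{-1}(\ell)$ is a smooth complete intersection curve of ample divisors in $A_1$. So $\operatorname{Pic}^0A_1\to\operatorname{Pic}^0C$ is injective, and $V_x|_C$ is simple by (V3). The restriction of $E$ to $\{x\}\times\pi_2^{-1}(\ell)$ is the image of $V_x|_C$ under an equivalence, so it is simple too. Letting $\ell$ vary shows that a trace-free endomorphism of the slice vanishes. The other direction is symmetric. ∎

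Choose the hyper-Kähler structures on the two factors so that $\psi$ carries the first triple of Kähler classes to the second. By Lemma 5.1, $\mu(x,\psi x)$ is a constant multiple of $q(x)$. So condition (a) of Proposition 2.1 holds. Corollary 2.3 now shows that, **for every choice of admissible kernels, $\mathbb P(E)$ is hyperholomorphic off $S$, and $S$ is $J$-analytic.**

**Proposition 5.3.** *The kernels $\mathcal K_i$ are Cohen–Macaulay. The sheaf $E$ is locally free and equals their convolution.*

*Proof.* Let $\Sigma_i\subset X\times_{B_i}X$ be the non-Cohen–Macaulay locus of $\mathcal K_i$. We first show that
$$S=f\big(\{(x,y,z)\in\mathcal Y:(x,y)\in\Sigma_1\text{ or }(z,y)\in\Sigma_2\}\big). \tag{5.1}$$

Fix $(x,y,z)\in\mathcal Y$. By equidimensionality there are finite maps of germs $(X,x)\to B_1\times\mathbb C^n$ and $(X,z)\to B_2\times\mathbb C^n$ lifting $\pi_1$ and $\pi_2$. Under the induced finite maps, $\mathcal K_1$ and $\mathcal K_2$ push forward to reflexive sheaves $R_1,R_2$ on the smooth germ $\mathbb C^n\times(X,y)$. The sheaf $\mathcal G$ pushes forward to $(R_1\otimes R_2)^{\vee\vee}$ on $\mathbb C^n\times(X,y)\times\mathbb C^n$, since both are reflexive and they agree outside codimension two.

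Each of $\mathcal K_1,\mathcal K_2,\mathcal G$ is Cohen–Macaulay at the given point exactly when its pushforward is free. By Lemma 2.2, $\mathcal G$ is Cohen–Macaulay at $(x,y,z)$ exactly when both kernels are. This proves (5.1).

Suppose $(x,y)\in\Sigma_1$. By (5.1), the $J$-analytic set $S_x=\{z:(x,z)\in S\}$ contains the Lagrangian fibre $\pi_2^{-1}(\pi_2y)$. By Lemma 2.4, $S_x=X$. This has two consequences.

(i) *The set $\mathrm{pr}_1(\Sigma_1)$ contains no component of a fibre of $\pi_1$.* Indeed, $\mathrm{pr}_1(\Sigma_1)\times X\subset S$. So for general $z$ this set lies in the proper $J$-analytic subset $\{x':(x',z)\in S\}$, and Lemma 2.4 applies.

(ii) *If $\Sigma_1\neq\emptyset$, then $\mathrm{pr}_2(\Sigma_1)$ contains a component of a fibre of $\pi_1$.* Indeed, $\Sigma_2$ is empty over $U_2$. So $S_x=X$ and (5.1) imply that the closed subset $\{y':(x,y')\in\Sigma_1\}$ of $\pi_1^{-1}(\pi_1x)$ dominates $B_2$. It therefore has dimension $n$.

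Statement (i) also holds for the transpose of $\mathcal K_1$, which is admissible. Together with (ii) this forces $\Sigma_1=\emptyset$. Symmetrically $\Sigma_2=\emptyset$, and $S=\emptyset$ by (5.1). The kernels are now flat over both factors, so their derived tensor product on $X^3$ is $\mathcal G$. ∎

This proves parts 2 and 3 of Theorem C. For part 1, take both $\mathcal K_i$ untransposed. The transpose of the kernel of an equivalence again defines an equivalence, so it suffices to prove the following.

**Proposition 5.4.** *Each $\mathcal K_i$ defines an autoequivalence of $D^b(X)$.*

*Proof.* By symmetry consider $\mathcal K=\mathcal K_1$ and $\pi=\pi_1$. Write $\mathcal K_x$ and $E_x$ for the slices at $x$. The complexes $R\operatorname{Hom}(\mathcal K_x,\mathcal K_{x'})$ form a perfect complex $Q$ on $X\times X$, of amplitude $[0,2n]$. Its support $\Gamma$ lies in $X\times_BX$.

**Step 1: $\dim\Gamma\le 2n$.** Relation (3.1) holds for $\mathcal K$ over $D\cap U$, by the argument in Proposition 3.2. It extends over $D$, as follows. The direct image of $\mathcal Hom(\mathcal K\otimes L_a,(1\times t_{Na})^*\mathcal K)$ on $W\times X_D$ is reflexive of rank one, so it is a line bundle $L'$. The evaluation map is a map of Cohen–Macaulay sheaves that is an isomorphism outside codimension two. So it is an isomorphism.

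Let $\Gamma'$ be a component of $\Gamma$, and let $Z\subset B$ be its image, of dimension $d$. Take $b\in Z$ general, and let $W$ be spanned by $d$ functions restricting to coordinates on $Z$ at $b$. Generic smoothness, applied to a stratification of $\pi^{-1}(Z)$, shows that $d(\pi^*a)$ has no zero on $X_b$ for $0\ne a\in W$. By Lemma 3.1, the fibres of $\Gamma'_b\to X_b$ have dimension at most $n-d$. Therefore
$$\dim\Gamma'\le d+n+(n-d)=2n. \tag{5.2}$$

By the acyclicity lemma, $Q$ has cohomology only in degree $2n$, and $H^{2n}(Q)$ is Cohen–Macaulay of pure dimension $2n$. By Serre duality, its fibre at $(x,x')$ is dual to $\operatorname{Hom}(\mathcal K_{x'},\mathcal K_x)$.

**Step 2: $\Gamma$ is the diagonal.** Suppose $\Gamma'$ is another component. Then $d<n$ by (V4), and equality holds in (5.2). So there is a component $C$ of $X_b$ with the following property: for every $x\in C$ there is a complete curve of points $x'$ with $\operatorname{Hom}(\mathcal K_{x'},\mathcal K_x)\ne0$.

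The transform by $\mathcal K_2$ is exact and faithful on sheaves supported on $X_b$. Indeed, $\mathcal K_2$ is faithfully flat over $X$, and $X_b\to B_2$ is finite. Hence $\operatorname{Hom}(E_{x'},E_x)\ne0$ for these pairs.

All the $E_x$ are projectively hyperholomorphic. So they are polystable, with the same rank and slope. By Bochner's principle, $E_x$ is non-simple exactly when $\mathcal End_0E_x$ has a nonzero $J$-holomorphic section. By semicontinuity and Lemma 5.2, this happens on a proper $J$-analytic subset of $X$. By Lemma 2.4 we can choose $x\in C$ with $E_x$ simple, hence stable.

Then $E_{x'}\cong E_x$ along a complete curve. On its normalization $C'$ we get $E|_{C'\times X}\cong L\boxtimes E_x$ for a line bundle $L$. So the $H^2\otimes H^2$ component of $\kappa_2(E)$ annihilates the nonzero class of this curve. This contradicts the nondegeneracy of the form in Lemma 5.1.

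**Step 3.** By (V4), $H^{2n}(Q)$ is generically a line bundle on the reduced diagonal. Being Cohen–Macaulay, it is a line bundle on the diagonal everywhere. So every $\mathcal K_x$ is simple, and distinct slices are orthogonal. Since $\omega_X$ is trivial, [Br] shows that $\mathcal K$ defines an equivalence. ∎

This completes the proof of Theorem C.

## 6. Proofs of Theorems A and B

Fix a connected component $\mathfrak M$ of the moduli space of marked hyper-Kähler manifolds, with integral lattice $(\Lambda,q)$. We use the following results.

1. The period map on $\mathfrak M$ is surjective. A member is projective if and only if it has an integral $(1,1)$-class of positive square [H1].
2. If two members have the same period, an analytic cycle on their product induces a graded isomorphism of their cohomology, compatible with the markings ([V2], [H2], [H1, Theorem 4.3]).
3. If $\mathrm{NS}=0$, the Kähler cone is the positive cone. Any two points of $\mathfrak M$ are joined by a chain of twistor lines in which consecutive lines meet at manifolds with $\mathrm{NS}=0$ ([V2], [H2]; see also [Ma, §5]).
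4. If $b_2\ge5$, there is a constant $c_0$ with the following property. If $\mathrm{NS}(X)$ has no vector with $-c_0\le q<0$, then the Kähler cone of $X$ is the positive cone [AV1, AV2].
5. (SYZ) A nontrivial nef isotropic line bundle has a positive power that is the pullback of an ample bundle under a Lagrangian fibration ([EM, Theorem 1.2], [OA]).
6. The action of an autoequivalence of $D^b(X)$ on cohomology normalizes the Looijenga–Lunts–Verbitsky algebra $\mathfrak g=\mathfrak g_{-2}\oplus\mathfrak g_0\oplus\mathfrak g_2$ [Ta, Theorem A].

The next lemma is Markman's [Ma, Lemma 4.1]. We include a proof to show that it does not depend on the deformation type.

**Lemma 6.1.** *For $E$ as in Theorem C, the class $\kappa(E)\sqrt{\operatorname{td}(X\times X)}$ induces an isomorphism $\phi$ with $\phi(H^k)=H^{4n-k}$ for all $k$.*

*Proof.* The map $\phi$ differs from the action of $E$ by multiplications by exponentials of degree-two classes. So it is invertible and normalizes $\mathfrak g$. Its inverse is given in the same way by the transpose of $E^\vee$. Hence $\phi(\mathrm{pt})$ and $\phi^{-1}(\mathrm{pt})$ both have degree-zero part $r$ and degree-two part $0$.

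The subalgebra $SH$ generated by $H^2$ is an irreducible $\mathfrak g$-module containing $1$ and $\mathrm{pt}$. The irreducible submodule $\phi(SH)$ is graded and has nonzero degree-zero part, so it equals $SH$. Thus $\phi$ preserves the unique closed orbit in $\mathbb P(SH_{\mathbb C})$. This orbit contains $[\mathrm{pt}]$, and its points with nonzero degree-zero part form the big cell $\{[e^x]:x\in H^2\}$. It follows that $\phi^{\pm1}(\mathrm{pt})=r\cdot1$.

So conjugation by $\phi$ exchanges the stabilizers $\mathfrak g_0\oplus\mathfrak g_{\pm2}$ of the lines through $\mathrm{pt}$ and $1$. It preserves their intersection $\mathfrak g_0$ and exchanges their nilradicals $\mathfrak g_{\pm2}$. It therefore sends the grading operator to its negative. ∎

**Proposition 6.2.** *Suppose $X\in\mathfrak M$ and $v\in\Lambda_{\mathbb Q}$ are as in Theorem C. Let $Y\in\mathfrak M$ be projective. Then $Y$ satisfies the Lefschetz standard conjecture. Moreover, there is a projective $Y'\in\mathfrak M$ with an algebraic degree-reversing isomorphism $H^*(Y)\to H^*(Y')$, such that $\rho_v:H^2(Y)\to H^2(Y')$ is an algebraic Hodge isometry.*

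*Proof.* Take $\varepsilon$ irrational in Theorem C. Then no nonzero rational class is orthogonal to both $\sigma$ and $\omega$. So a very general member of the twistor family of $X\times X$ is a product $X_1\times X_2$ with $\mathrm{NS}(X_i)=0$. The map $\psi$ is a Hodge isometry between the two factors and preserves their positive cones. The hyperholomorphic connection makes $\mathbb P(E)$ a holomorphic projective bundle $P$ on $X_1\times X_2$.

We claim that $P$ deforms along every twistor line through $X_1$. Let $\omega'$ be a Kähler class on $X_1$. Then $\psi\omega'$ is Kähler on $X_2$, by fact 3. The Azumaya algebra of $P$ is polystable for the previous Kähler class. All slopes on $X_1\times X_2$ vanish, so it is polystable for $(\omega',\psi\omega')$ as well.

By Uhlenbeck–Yau [UY] this algebra has a Hermite–Einstein connection. Its multiplication is parallel by Bochner's principle, so the connection comes from a $PU(r)$-connection on $P$. Condition (a) of Proposition 2.1 holds, because $\kappa_2$ is topological. Condition (b) also holds: a slice with no parallel sections for the previous connection has no holomorphic ones. So the new connection is hyperholomorphic, which proves the claim.

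Repeat this along a chain of twistor lines from $X_1$ to $Y$. We obtain $Y'\in\mathfrak M$, a Hodge isometry $\psi:H^2(Y)\to H^2(Y')$, and a holomorphic projective bundle $P$ on $Y\times Y'$ topologically equal to $\mathbb P(E)$. By fact 1, $Y'$ is projective, and hence so is $P$.

The pullback of $\kappa(E)$ to $P$ is $\kappa(T_{\rm rel}\oplus\mathcal O)$, by the Euler sequence. Multiplying by $c_1(T_{\rm rel})^{r-1}$ and pushing forward shows that $\kappa(E)$ is algebraic on $Y\times Y'$. So the degree-reversing isomorphism $\phi$ of Lemma 6.1 is algebraic.

For an ample class $H'$ on $Y'$ and $k\le2n$, the composition
$$H^{4n-k}(Y)\xrightarrow{\ \phi\ }H^k(Y')\xrightarrow{\ H'^{\,2n-k}\ }H^{4n-k}(Y')\xrightarrow{\ {}^t\phi\ }H^k(Y)$$
is an algebraic isomorphism. The existence of such isomorphisms is equivalent to the Lefschetz standard conjecture for $Y$ [Kl, Theorem 2.9].

Finally, $\kappa_2(E)$ induces a nonzero multiple of the map $x^*\mapsto\rho_vx$. The map $x\mapsto x^*$ is algebraic. Indeed, for an ample class $H$ on $Y$, the Fujiki relation expresses $x^*$ as a fixed linear combination of $H^{2n-2}x$ and $(\int xH^{2n-1})H^{2n-1}$. So $\rho_v$ is algebraic. ∎

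Now assume $b_2\ge5$. Fix a prime $p>c_0$ that does not divide $2\operatorname{disc}\Lambda$. Call $v\in\Lambda$ *good* if it is primitive, $q(v)\neq0$, and $p\mid q(v)$.

**Lemma 6.3.** *The reflections in good vectors generate $O(\Lambda_{\mathbb Q})$. For every good $v$ there is $X\in\mathfrak M$ as in Theorem C with $v\in\mathrm{NS}(X)$.*

*Proof.* Reflections generate $O(\Lambda_{\mathbb Q})$. Let $v$ be primitive and non-isotropic. Isotropic vectors span $\Lambda/p\Lambda$, so there is a good $u$ with $p\nmid q(u,v)$. The vector $\rho_u(v)$ is proportional to $q(u)v-2q(u,v)u$, which is a nonzero multiple of $u$ modulo $p$. So it is proportional to a good vector $v'$, and $\rho_v=\rho_u\rho_{v'}\rho_u$.

Now let $v$ be good. Over $\mathbb F_p$ the quadratic space $v^\perp/v$ has dimension at least three, so it is isotropic. Thus $v$ lies in a totally isotropic plane $\langle v,\bar e\rangle$ modulo $p$.

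The quadric $q=0$ has a rational point by Meyer's theorem, so it satisfies weak approximation. With Hensel's lemma we find an isotropic $e\in\Lambda$ that reduces to a nonzero multiple of $\bar e$ and has $q(e,v)\ne0$. The lattice $L=\Lambda\cap(\mathbb Qv+\mathbb Qe)$ has signature $(1,1)$, its two isotropic lines are rational, and $q(L)\subset p\mathbb Z$.

By fact 1 there is a projective $X\in\mathfrak M$ with $\mathrm{NS}(X)=L$. By fact 4, both isotropic boundary rays of its positive cone in $L_{\mathbb R}$ are nef. By fact 5 they define two Lagrangian fibrations. ∎

**Proof of Theorem A.** Combine Lemma 6.3 and Proposition 6.2. ∎

**Proof of Theorem B.** Mark $Y$ and $Z$ so that they lie in the same component $\mathfrak M$. By Lemma 6.3, the given isometry is a product $\rho_{v_k}\cdots\rho_{v_1}$ with all $v_i$ good. Proposition 6.2 gives projective manifolds $Y=Y_0,Y_1,\dots,Y_k$ in $\mathfrak M$ such that each $\rho_{v_i}:H^2(Y_{i-1})\to H^2(Y_i)$ is an algebraic Hodge isometry. Then $Y_k$ and $Z$ have the same period. Fact 2 shows that the given isometry is algebraic.

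The same chain gives an algebraic isomorphism $H^*(Y)\to H^*(Z)$ that preserves or reverses degrees. In the second case, compose with the Lefschetz involution, which is algebraic by Theorem A. Under the standard conjectures the inverse of an algebraic isomorphism is algebraic [Kl]. So the homological motives are isomorphic. ∎

**Remark 6.4.** Proposition 6.2 does not assume $b_2\ge5$. The proof of [Li, Proposition 3.1] deforms any hyper-Kähler manifold with a Lagrangian fibration to a projective one with two different Lagrangian fibrations. When $b_2=4$ this deformation has Picard number two. So Theorem A also holds for every deformation class with $b_2=4$ that contains a Lagrangian fibration.

## References

[ACLS] G. Ancona, M. Cavicchi, R. Laterveer, G. Saccà, *Relative and absolute Lefschetz standard conjectures for some Lagrangian fibrations*, J. London Math. Soc. (2025).

[Ar] D. Arinkin, *Cohomology of line bundles on compactified Jacobians*, Math. Res. Lett. 18 (2011); *Autoduality of compactified Jacobians for curves with plane singularities*, J. Algebraic Geom. 22 (2013).

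[AV1] E. Amerik, M. Verbitsky, *Rational curves on hyperkähler manifolds*, IMRN (2015).

[AV2] E. Amerik, M. Verbitsky, *Collections of orbits of hyperplane type in homogeneous spaces, homogeneous dynamics, and hyperkähler geometry*, IMRN (2020).

[BKR] T. Bridgeland, A. King, M. Reid, *The McKay correspondence as an equivalence of derived categories*, J. Amer. Math. Soc. 14 (2001).

[BM] T. Bridgeland, A. Maciocia, *Fourier–Mukai transforms for K3 and elliptic fibrations*, J. Algebraic Geom. 11 (2002).

[Bo] R. Bott, *On a topological obstruction to integrability*, Proc. Sympos. Pure Math. 16 (1970).

[Br] T. Bridgeland, *Equivalences of triangulated categories and Fourier–Mukai transforms*, Bull. London Math. Soc. 31 (1999).

[BS] S. Bando, Y.-T. Siu, *Stable sheaves and Einstein–Hermitian metrics*, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.

[Bu] N. Buskin, *Every rational Hodge isometry between two K3 surfaces is algebraic*, J. Reine Angew. Math. 755 (2019).

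[CM] F. Charles, E. Markman, *The standard conjectures for holomorphic symplectic varieties deformation equivalent to Hilbert schemes of K3 surfaces*, Compos. Math. 149 (2013).

[DWZ] W. Donovan, C. Wang, N. Zhang, *D-equivalence conjecture for hyperkähler varieties of generalized Kummer type*, arXiv:2611.04118.

[EM] P. Engel, M. Mauri, *Hyperkähler SYZ conjecture*, arXiv:2610.12277.

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[FF] S. Floccari, L. Fu, *On the Hodge conjecture for hyper-Kähler varieties of generalized Kummer type of dimension divisible by four*, arXiv:2610.31740.

[FFZ] S. Floccari, L. Fu, Z. Zhang, *On the motive of O'Grady's ten-dimensional hyper-Kähler varieties*, arXiv:1911.06572.

[Fo] J. Foster, *The Lefschetz standard conjectures for IHSMs of generalized Kummer deformation type in certain degrees*, Eur. J. Math. (2024).

[H1] D. Huybrechts, *Compact hyperkähler manifolds: basic results*, Invent. Math. 135 (1999); erratum, 152 (2003).

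[H2] D. Huybrechts, *A global Torelli theorem for hyperkähler manifolds (after M. Verbitsky)*, Astérisque 348 (2012).

[H3] D. Huybrechts, *Motives of isogenous K3 surfaces*, Comment. Math. Helv. 94 (2019).

[HL] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge, 2010.

[HS] M. Hartlieb, S. Shah, *Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations*, arXiv:2608.13403.

[IZ] K. Ito, H. Zou, *Semisimplicity, purity and Mumford–Tate conjecture for hyper-Kähler varieties*, arXiv:2610.07890.

[K1] J. Kollár, *Higher direct images of dualizing sheaves I*, Ann. of Math. 123 (1986).

[K2] J. Kollár, *Lectures on Resolution of Singularities*, Princeton, 2007.

[KK] G. Kapustka, M. Kapustka, *Constructions of derived equivalent hyper-Kähler fourfolds*, preprint.

[Kl] S. Kleiman, *Algebraic cycles and the Weil conjectures*, in Dix exposés sur la cohomologie des schémas, North-Holland, 1968.

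[Li] Z. Liu, *Smoothness criterion for Fano orbifolds and bases of Lagrangian fibrations*, arXiv:2610.20496.

[Ma] E. Markman, *Rational Hodge isometries of hyper-Kähler varieties of $K3^{[n]}$ type are algebraic*, Compos. Math. 160 (2024).

[Mt] D. Matsushita, *On fibre space structures of a projective irreducible symplectic manifold*, Topology 38 (1999); *Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds*, Math. Res. Lett. 7 (2000).

[Mu] S. Mukai, *Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves*, Nagoya Math. J. 81 (1981).

[OA] OpenAI, *The strong hyperkähler SYZ conjecture*, preprint, 2026, github.com/openai/math.

[Ta] L. Taelman, *Derived equivalences of hyperkähler varieties*, Geom. Topol. 27 (2023).

[UY] K. Uhlenbeck, S.-T. Yau, *On the existence of Hermitian–Yang–Mills connections in stable vector bundles*, Comm. Pure Appl. Math. 39 (1986).

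[V1] M. Verbitsky, *Hyperholomorphic bundles over a hyper-Kähler manifold*, J. Algebraic Geom. 5 (1996).

[V2] M. Verbitsky, *Mapping class group and a global Torelli theorem for hyperkähler manifolds*, Duke Math. J. 162 (2013); errata, 169 (2020).

[Vo] C. Voisin, *On the Lefschetz standard conjecture for Lagrangian covered hyper-Kähler varieties*, Adv. Math. 396 (2022).

[WW] X. Wen, Y. Wen, *On the Hodge conjecture for hyper-Kähler varieties of generalized Kummer type: the remaining cases*, arXiv:2612.01140.
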